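\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{tikz-cd}
\usepackage{hyperref}

\def\G{{\sf G}}
\def\M{{\sf M}}
\def\N{{\sf N}}
\def\V{{\sf V}}
\def\A{{\sf A}}
\def\D{{\sf D}}
\def\R{\mathbb R}
\def\g{\mathfrak g}
\def\n{\mathfrak n}
\def\p{\mathfrak p}
\def\E{\mathcal E}
\def\Sc{\mathcal S}
\def\Ad{{\rm Ad}}
\def\ad{{\rm ad}}
\def\supp{{\rm supp}}
\def\spec{{\rm sp}}
\providecommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Symmetry implies the Wiener property for locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A locally compact group $\G$ has the Wiener property if every proper closed two-sided ideal of $L^1(\G)$ is annihilated by an irreducible unitary representation. We prove that this holds whenever $L^1(\G)$ is symmetric, which settles a question going back to Leptin. No growth or countability condition is imposed. The proof shows that a non-zero bounded representation of such a group in a Banach space cannot send all of $L^1(\G)$ to quasinilpotent operators. We also obtain a version for crossed products with unital coefficients, and we show that connected symmetric groups are $^*$-regular.
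\end{abstract}

%---------------------------------------------------------------
\section{Introduction}\label{intro}
%---------------------------------------------------------------

The subject of this paper is Wiener's Tauberian theorem on a Hausdorff locally compact group $\G$, and its dependence on the spectral theory of $L^1(\G)$. Three classical properties are involved.

\begin{defn}\label{three}
A Banach $^*$-algebra is called
\begin{enumerate}
\item[(i)] {\it symmetric} (or Hermitian) if its self-adjoint elements have real spectrum;
\item[(ii)] {\it Wiener} if each proper closed two-sided ideal is annihilated by a non-zero topologically irreducible $^*$-representation;
\item[(iii)] {\it weakly Wiener} if each proper closed two-sided ideal lies in a primitive ideal.
\end{enumerate}
The same words are applied to $\G$ when the algebra is $L^1(\G)$.
\end{defn}

For $\G=\R$, property (ii) is Wiener's theorem \cite{Wi}. Its systematic study for non-commutative groups began with Leptin \cite{Le1}; see \cite[Ch.\,12]{Pa} for a survey. It holds for semidirect products of Abelian groups \cite{Le1}, for nilpotent groups \cite{Lu1} and for compactly generated groups of polynomial growth \cite{Lo}. It fails for non-compact connected semisimple Lie groups and for a four-dimensional solvable group \cite{LP,Pa}. Carter and White \cite{CW} recently found many totally disconnected groups for which it fails.

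\smallskip
In a symmetric algebra, (ii) and (iii) are equivalent. This raises the question, which goes back to \cite{Le1}, whether the symmetry of a group already forces the Wiener property. A positive answer was known for classes in which (iii) can be checked separately. The main ones are the totally disconnected groups, where $L^1(\G)$ has an approximate unit made of idempotents, and the groups of polynomial growth, where one has Dixmier's functional calculus \cite{Di1,HJLP,Lu1}. A recent account is in \cite{Ca}. Symmetric groups are amenable \cite{SW}, and the discrete ones have polynomial growth by a new theorem of Omland \cite{Om}. However, many connected symmetric groups grow exponentially \cite{LP,Po1,Po3}, and to our knowledge the question has remained open. {\it We prove that every symmetric locally compact group is Wiener.}

\smallskip
One of our tools has a counterpart in the paper \cite{FJM} of Flores, Jaur\'e and M\u antoiu. They disintegrate a representation of a cross-sectional algebra, possibly acting in a Banach space, into a representation of the underlying bundle. They also apply bundle representations fibre by fibre, which gives a map $\Upsilon$ from sections to operator-valued functions on the base. In \cite{FJM} these devices serve to prove symmetry. Here a similar map helps to draw consequences from it. Our base is a vector group, so the functions produced by $\Upsilon$ have Fourier transforms, and we use both the analyticity and the injectivity of the transform.

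\smallskip
Section \ref{lie} treats connected Lie groups and contains most of the work. Section \ref{general} treats arbitrary groups. We describe them in turn.

%---------------------------------------------------------------
\subsection{The case of connected Lie groups}
%---------------------------------------------------------------

A connected symmetric Lie group $\G$ has a normal subgroup $\M$ of polynomial growth such that $\V=\G/\M$ is a vector group. The characters of $\V$ act on $L^1(\G)$ by multiplication. Theorem \ref{rigid} says that they fix every primitive ideal of $C^*(\G)$, except for those coming from finitely many quotients of smaller dimension. Thus the dual of $\G$ is polynomially induced, a notion due to Boidol \cite{Bo2}. For exponential groups this was known from \cite{Bo1,Bo2,Po1}. Our proof uses a mixed-norm estimate of the kind found in \cite{Po1,HLM}, together with the fact that a holomorphic family of operators with real spectra has constant spectrum \cite[Sect.\,3.4]{Au}.

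\smallskip
Information on $C^*(\G)$ does not by itself exclude a radical quotient of $L^1(\G)$. This is done in Theorem \ref{crucial}. By a theorem of Poguntke \cite{Po2}, the primitive quotients of $C^*(\G)$ contain projections. Symmetry turns such a projection into an idempotent in a suitable quotient of $L^1(\G)$. If the idempotent acts as zero in a Banach space, then by continuity so do all its transforms under $\widehat\V$. Hence it is killed by $\Upsilon$, and this can be tested in the unit fibre $L^1(\M)$. To reach the right quotient we use a nilpotency argument that originates in Ludwig's work \cite{Lu2}.

%---------------------------------------------------------------
\subsection{The case of arbitrary groups}
%---------------------------------------------------------------

Write $\G_0$ for the identity component of $\G$. The following diagram places the results among the known implications.
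\[
\begin{tikzcd}[arrows=Rightarrow]
\G\ {\rm symmetric}\arrow{r}{I_1} & \G\ {\rm Wiener}\arrow{d}{I_2} & \\
\G_0\ {\rm symmetric}\arrow{r}{I_3} & \G\ {\rm weakly\ Wiener} & \G\ {\rm of\ polynomial\ growth}\arrow{l}[swap]{I_4}
\end{tikzcd}
\]
The arrow $I_2$ is elementary, and $I_4$ is the classical result recalled above. {\it The main results of the paper are $I_1$ and $I_3$}; they form Theorem \ref{main}.

\smallskip
One cannot reverse $I_1$. The discrete group $\mathbb Z[1/2]\rtimes\mathbb Z$ is Wiener by \cite{Le1}, and it is not symmetric by \cite{Je}. Moreover, $I_1$ is false for general Banach $^*$-algebras: there are symmetric Beurling algebras on $\R$ in which Wiener's theorem fails \cite{Vr}.

\smallskip
In Section \ref{crossed} we extend the result to crossed products with unital coefficients. In Section \ref{regular} we deduce from Theorem \ref{rigid} that connected symmetric groups are $^*$-regular. We do not decide whether connectedness is needed for this last statement.

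\smallskip
All involutions are isometric, and $r(\cdot)$ denotes the spectral radius. We use three standard facts about a symmetric Banach $^*$-algebra $\mathfrak B$; see \cite{Le2} and \cite[Ch.\,10,\,11]{Pa}.
\begin{enumerate}
\item[(S1)] Closed $^*$-subalgebras of $\mathfrak B$ and quotients of $\mathfrak B$ by closed $^*$-ideals are symmetric. In particular, open subgroups and quotients of symmetric groups are symmetric.
\item[(S2)] Every primitive ideal of $\mathfrak B$ is the kernel of a topologically irreducible $^*$-representation.
\item[(S3)] If $b=b^*\in\mathfrak B$, then $r(b)$ is the supremum of $\norm{\rho(b)}$ over the topologically irreducible $^*$-representations $\rho$.
\end{enumerate}

%---------------------------------------------------------------
\section{The case of connected Lie groups}\label{lie}
%---------------------------------------------------------------

%---------------------------------------------------------------
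\subsection{A bundle over a vector group and the results for Lie groups}\label{setup}
%---------------------------------------------------------------

Throughout Section \ref{lie}, $\G$ is a connected symmetric Lie group. It is amenable \cite{SW}, so its Lie algebra is $\g=\mathfrak k\ltimes\mathfrak r$, with $\mathfrak k$ compact semisimple and $\mathfrak r$ the radical. Let $\n$ be the nilradical. Then $[\g,\mathfrak r]\subset\n$, and $\g/\n$ is a compact Lie algebra.

\smallskip
Let $\A\subset{\rm Aut}(\n)$ be the identity component, for the ordinary topology, of the real Zariski closure of $\Ad(\G)|_\n$. The groups $\A$ and $\G$ have the same invariant subspaces in $\n$. We need the following standard properties of real algebraic groups.
\begin{enumerate}
\item[(A1)] The derived algebra of ${\rm Lie}(\A)$ is $\ad[\g,\g]|_\n$, which is contained in $\ad(\mathfrak k+\n)|_\n$.
\item[(A2)] The orbits of $\A$ in $\n^*$ are locally closed, and the maps from $\A$ onto the orbits are open.
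\item[(A3)] Each stabilizer $\A_\nu$, $\nu\in\n^*$, has a closed connected cocompact subgroup which is triangularizable over $\R$.
\end{enumerate}

Fix a composition series of the $\G$-module $\n$. On each of its $q$ factors, $\n$ acts trivially, and by Schur's lemma the image of $\mathfrak r$ lies in a field $\R$ or $\mathbb C$ commuting with $\mathfrak k$. So $\G$, and hence $\A$, acts on the $i$-th factor by similarities of some Euclidean norm. Write $e^{\lambda_i}$ for the ratio of similarity and put
\[
\Lambda:={\rm span}_\R\{\lambda_1,\dots,\lambda_q\}\subset{\rm Hom}(\A,\R)\,.
\]
We also evaluate elements of $\Lambda$ on $\G$, through $\Ad$. Set
\[
\M:=\{g\in\G\mid\lambda_1(g)=\dots=\lambda_q(g)=0\}\,,\qquad\V:=\G/\M\,.
\]
The group $\V$ is isomorphic to a linear subspace of $\R^q$. Therefore $\M$ is connected, and every $\chi\in\widehat\V$ has the form $e^{i\mu}$ with $\mu\in\Lambda$. All eigenvalues of elements of $\Ad(\M)$ have modulus one. So $\M$ has polynomial growth \cite{Gu}, and it is symmetric \cite{Lu1,Lo}.

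\smallskip
For $J\subset\{1,\dots,q\}$, consider the submodules $\mathfrak m\subset\n$ such that the ratio of $\A$ on each composition factor of $\n/\mathfrak m$ belongs to $\{e^{\lambda_i}\mid i\in J\}$. This family is stable under intersections. Its smallest member $\n_J$ is an ideal of $\g$. Let $\mathcal J$ be the finite set of those $J$ for which $\n_J\ne0$. For $J\in\mathcal J$, the closure $\N_J$ of $\exp\n_J$ is a normal subgroup of $\G$ of positive dimension, contained in $\M$.

\begin{defn}\label{generic}
\begin{enumerate}
\item[(i)] A representation $\rho\in\widehat\G$ is {\it generic} if it is non-trivial on $\N_J$ for every $J\in\mathcal J$.
\item[(ii)] A {\it module} over a locally compact group is a pair $(T,\E)$, where $T$ is a uniformly bounded, strongly continuous representation in a complex Banach space $\E$. The integrated action of finite measures is also denoted by $T$.
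\end{enumerate}
\end{defn}

The two results of this section are proved in Sections \ref{proofrigid} and \ref{proofcrucial}.

\begin{thm}\label{rigid}
Let $\G$ be a connected symmetric Lie group and let $\rho\in\widehat\G$ be generic. Then $\rho$ and $\chi\otimes\rho$ have the same kernel in $C^*(\G)$ for every $\chi\in\widehat\V$.
\end{thm}

\begin{thm}\label{crucial}
Let $(T,\E)$ be a non-zero module over a connected symmetric Lie group $\G$. Then $r\big(T(a)\big)>0$ for some self-adjoint $a\in C_{\rm c}(\G)$.
\end{thm}

Both proofs use the description of $L^1(\G)$ as the cross-sectional algebra of a Banach $^*$-algebraic bundle over $\V$. The fibre over $g\M$ is the space of measures $\delta_g*L^1(\M)$. Fix a Borel section $\tau:\V\to\G$ and, for $F\in L^1(\G)$, put $F_x(m):=F(\tau(x)m)$. By Weil's formula, $F\mapsto(F_x)_{x\in\V}$ is an isometry onto $L^1\big(\V,L^1(\M)\big)$. A module $(T,\E)$ represents all the fibres, and in analogy with \cite{FJM} we define
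\[
\big[\Upsilon_T(F)\big](x):=T(\tau(x))\,T(F_x)\in\mathbb B(\E)\,.
\]
Its Fourier transform is given by
\begin{equation}\label{fourier}
\int_\V\chi(x)\big[\Upsilon_T(F)\big](x)\xi\,dx=T(\chi F)\xi\,,\qquad\chi\in\widehat\V,\ \xi\in\E\,.
\end{equation}

%---------------------------------------------------------------
\subsection{Functional calculus on groups of polynomial growth}
%---------------------------------------------------------------

Let ${\sf H}$ be a connected Lie group of polynomial growth, and let $\ell$ be the word length defined by a compact symmetric neighborhood of the unit. The space
\[
\Sc({\sf H}):=\big\{w\,\big\vert\,(1+\ell)^kw\in L^2({\sf H})\ \text{for all}\ k\big\}
\]
is a $^*$-subalgebra of $L^1({\sf H})$. It contains $C_{\rm c}({\sf H})$ and is stable under the automorphisms of ${\sf H}$. For a closed set $X\subset\widehat{\sf H}$, put
\[
\Sc_X:=\{w\in\Sc({\sf H})\mid\sigma(w)=0\ \text{for all}\ \sigma\in X\}\,.
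\]
The next lemma is a form of the calculus of Dixmier and Hulanicki \cite{Di1,Hu}. We include a proof, since it matters that the exponent does not depend on $w$.

\begin{lem}\label{calculus}
\begin{enumerate}
\item[(i)] There is an integer $k_0$ such that $\norm{e^{itw}-1}_1\le C_w(1+|t|)^{k_0}$ for all $w=w^*\in\Sc({\sf H})$ and $t\in\R$.
\item[(ii)] If $X\subset\widehat{\sf H}$ is closed and $\sigma\notin X$, then $\sigma(\Sc_X)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $L$ be left convolution by $w$ in $L^2({\sf H})$, let $U_t:=e^{itL}$, and let $\partial$ be the commutator with multiplication by $\min(\ell,R)$. Since $|\ell(x)-\ell(y)|\le\ell(xy^{-1})$, we have $\norm{\partial^jL}\le\norm{\ell^jw}_1<\infty$. The formula $\partial U_t=i\int_0^tU_s(\partial L)U_{t-s}\,ds$ and the Leibniz rule give by induction $\norm{\partial^jU_t}\le C_j(1+|t|)^j$, uniformly in $R$. Commuting powers of $\min(\ell,R)$ past $U_t$ and letting $R\to\infty$, we get $\norm{(1+\ell)^kU_tw}_2\le C'_k(1+|t|)^k$. As $e^{itw}-1=i\int_0^tU_sw\,ds$, it follows that
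\begin{equation}\label{growth}
\norm{(1+\ell)^k(e^{itw}-1)}_2\le C'_k(1+|t|)^{k+1}.
\end{equation}
Choose $k$ with $(1+\ell)^{-k}\in L^2({\sf H})$ and apply the Cauchy--Schwarz inequality.

\smallskip
(ii) Take a positive $c\in C^*({\sf H})$ vanishing on $X$, with $\norm{\sigma(c)}=1$. Take $w=w^*\in C_{\rm c}({\sf H})$ within $1/4$ of $c$ in the $C^*$-norm. Let $\varphi\in C_{\rm c}^\infty(\R)$ be $0$ on $[-1/4,1/4]$ and $1$ on $[3/4,5/4]$. Write $\varphi(s)=\int\psi(t)(e^{its}-1)\,dt$, with $\psi$ a Schwartz function. By \eqref{growth}, $w':=\int\psi(t)(e^{itw}-1)\,dt$ lies in $\Sc({\sf H})$. It equals $\varphi(w)$ in $C^*({\sf H})$, so $w'\in\Sc_X$ and $\sigma(w')\ne0$.
\end{proof}

%---------------------------------------------------------------
\subsection{Decay of compressed representations}\label{decaysec}
%---------------------------------------------------------------

Let $\N$ be the simply connected group with Lie algebra $\n$. Through the canonical morphism $\N\to\G$ we restrict representations of $\G$ to $\N$, and we view elements of $L^1(\N)$ as measures on $\G$. An element $h\in\A$ acts on $\N$, on $L^1(\N)$ by pushing measures forward, and on $\widehat\N$ by $h\pi:=\pi\circ h^{-1}$. The Kirillov map $\n^*/\N\to\widehat\N$ is an $\A$-equivariant homeomorphism \cite{Br}.

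\smallskip
Fix $\rho\in\widehat\G$. By irreducibility, any two non-empty $\G$-invariant relatively open subsets of $\supp(\rho|_\N)$ intersect. This support is a second countable Baire space, so it contains a point $\pi$ with dense $\G$-orbit. With $\Omega:=\A\pi$ we then have
\begin{equation}\label{support}
\pi\in\supp(\rho|_\N)\subset\overline\Omega\,.
\end{equation}
Let $\nu\in\n^*$ correspond to $\pi$, and let $\D\subset\A_\nu$ be as in (A3).

\smallskip
Refine the lower central series of $\n$ to a complete $\D$-invariant flag $(\mathfrak f_l)_l$. Its members are ideals. The Vergne polarization $\p_0$ at $\nu$ is the sum of the radicals of the forms $\nu([\cdot,\cdot])|_{\mathfrak f_l}$, so it is $\D$-invariant. The distinct subalgebras among the $\p_0+\mathfrak f_l$ form a $\D$-invariant chain
\[
\p_0\subset\p_1\subset\dots\subset\p_s=\n\,,\qquad\dim(\p_j/\p_{j-1})=1\,.
\]
Put $\gamma_j(d):=\det\big(d|_{\n/\p_j}\big)$ for $d\in\D$ and $0\le j\le s$; thus $\gamma_s=1$. A connected triangularizable group of similarities consists of positive scalars. So $\D$ acts on the composition factors of $\n$ by the scalars $e^{\lambda_i}$. In particular, each $\log\gamma_j$ is the restriction to $\D$ of an element of $\Lambda$.

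\begin{lem}\label{decay}
There is a self-adjoint $p\in L^1(\N)$, with $\rho(p)\ne0$, such that
\begin{equation}\label{bound}
\sup_{g\in\G}\,e^{|\mu(g)|}\,\norm{\rho(p)\rho(g)\rho(p)}<\infty
\end{equation}
whenever $\mu\in\Lambda$ and $\mu|_\D=\frac12\log\gamma_j$ for some $j\in\{0,\dots,s\}$.
\end{lem}

\begin{proof}
We start with an estimate for $\pi$. Put ${\sf P}_j:=\exp\p_j\subset\N$. Realize $\pi$ by left translations on the functions $\xi$ on $\N$ which satisfy $\xi(nb)=e^{-i\nu(\log b)}\xi(n)$ for $b\in{\sf P}_0$ and are square integrable on $\N/{\sf P}_0$. Choose $Y_j\in\p_j\setminus\p_{j-1}$. In the coordinates $\exp(t_sY_s)\cdots\exp(t_1Y_1)$, the Fr\'echet space $\mathcal H_\pi^\infty$ of smooth vectors is the Schwartz space of $\R^s$ \cite[Sect.\,4.1]{CG}. Define a function on $\N/{\sf P}_j$ by
\[
|\xi|_j(n{\sf P}_j):=\Big(\int_{{\sf P}_j/{\sf P}_0}|\xi(nb)|^2\,db\Big)^{1/2}.
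\]
In coordinates, this is the $L^2$-norm in $t_1,\dots,t_j$. So its supremum and its integral are bounded when $\xi$ runs over a bounded subset of $\mathcal H_\pi^\infty$.

For $d\in\D$, the operator $W(d)\xi:=\gamma_0(d)^{-1/2}\,\xi\circ d^{-1}$ is unitary, and $W(d)\pi(n)W(d)^{-1}=\pi(d(n))$. A change of variables in ${\sf P}_j/{\sf P}_0$ gives
\[
|W(d)\xi|_j=\gamma_j(d)^{-1/2}\,|\xi|_j\circ d^{-1}.
\]
The operator $\pi(n)$ only translates $|\xi|_j$. The Cauchy--Schwarz inequality on ${\sf P}_j/{\sf P}_0$ therefore yields
\begin{equation}\label{mixed}
\big|\langle\pi(n)W(d)\xi,\eta\rangle\big|\le\gamma_j(d)^{-1/2}\,\big(\sup|\xi|_j\big)\int_{\N/{\sf P}_j}|\eta|_j\,,\qquad n\in\N,\ d\in\D\,.
\end{equation}

Next we choose $p$. Let $\mathcal U$ be a compact neighborhood of the unit in $\A$. By (A2), $\mathcal U\pi$ is a neighborhood of $\pi$ in $\overline\Omega$. Lemma \ref{calculus}(ii) provides $p_0\in L^1(\N)$ which vanishes on $\overline\Omega\setminus\mathcal U\pi$ but not at $\pi$. Take $f\in C^\infty_{\rm c}(\N)$ with $\pi(p_0*f)\ne0$ and set
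\[
p:=f^**p_0^**p_0*f\,.
\]
Then $\pi(p)\ne0$, so $\rho(p)\ne0$ by \eqref{support}. All derivatives can be put on the factor $f^*$. Hence, when $h$ runs over a compact subset of $\A$, the operators $\pi(hp)$ send the unit ball into one bounded subset of $\mathcal H^\infty_\pi$.

\smallskip
Now let $g\in\G$ and $h:=\Ad(g)|_\n$. By \eqref{support},
\[
\norm{\rho(p)\rho(g)\rho(p)}=\norm{\rho(p*hp)}\le\sup_{y\in\overline\Omega}\norm{y(p)\,y(hp)}\,.
\]
Suppose that $y(p)\,y(hp)\ne0$. Then $y=u\pi$ and $h^{-1}y=u'\pi$, with $u,u'\in\mathcal U$. So $u^{-1}hu'$ belongs to the stabilizer of $\pi$, which is $\A_\nu\Ad(\N)$. By (A3),
\begin{equation}\label{factor}
u^{-1}hu'=\kappa\,\Ad(n)\,d\,,
\end{equation}
where $n\in\N$, $d\in\D$, and $\kappa$ lies in a fixed compact subset of $\A_\nu$. The elements $p_1:=(u\kappa)^{-1}p$ and $p_2:=u'^{-1}p$ are self-adjoint. Since $\kappa$ fixes $\pi$, we obtain
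\[
\norm{y(p)\,y(hp)}=\norm{\pi\big(p_1*\Ad(n)d\,p_2\big)}=\norm{\pi(p_1)\pi(n)W(d)\pi(p_2)}\le C\,\gamma_j(d)^{-1/2}
\]
from \eqref{mixed}, with $C$ independent of $g$ and $y$. Since $\mu$ vanishes on $\Ad(\N)$, \eqref{factor} shows that $\mu(g)-\mu(d)$ is bounded. Thus $\norm{\rho(p)\rho(g)\rho(p)}\le C'e^{-\mu(g)}$. The left side does not change if $g$ is replaced by $g^{-1}$, and \eqref{bound} follows.
\end{proof}

%---------------------------------------------------------------
\subsection{Proof of Theorem \ref{rigid}}\label{proofrigid}
%---------------------------------------------------------------

By \eqref{bound}, the map $\Upsilon_\rho$ sends the whole corner $p*L^1(\G)*p$ to functions which are integrable against the weight $e^{|\mu|}$. Their Fourier transforms extend to a strip. The next lemma confronts this with symmetry. We omit the convolution sign.

\begin{lem}\label{strip}
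Let $\rho\in\widehat\G$, $\mu\in\Lambda$ and $p=p^*\in L^1(\N)$ satisfy $\rho(p)\ne0$ and \eqref{bound}. Then all the representations $\rho_t:=e^{it\mu}\otimes\rho$, $t\in\R$, have the same kernel in $C^*(\G)$.
\end{lem}

\begin{proof}
For $F\in L^1(\G)$ and $|{\rm Re}\,z|<1$, put
\[
K_F(z):=\int_\G F(g)\,e^{z\mu(g)}\rho(p)\rho(g)\rho(p)\,dg=\int_\V e^{z\mu(x)}\big[\Upsilon_\rho(pFp)\big](x)\,dx\,.
\]
This is a holomorphic operator-valued function, and $K_F(it)=\rho_t(pFp)$. The identity $K_FK_{F'}=K_{Fp^2F'}$ holds on the imaginary axis, hence on the whole strip.

\smallskip
Let $F=F^*$ and $\zeta\in\mathbb C\setminus\R$. By symmetry, $R:=(\zeta-pFp)^{-1}$ exists in the unitization of $L^1(\G)$. The function $F':=F+FpRpF$ satisfies
\[
Fp^2F'=F'p^2F=\zeta(F'-F)\,.
\]
It follows that $(\zeta-K_F)(\zeta+K_{F'})=(\zeta+K_{F'})(\zeta-K_F)=\zeta^2$. So $K_F(z)$ has real spectrum for every $z$ in the strip.

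\smallskip
Fix $c\in\R$. By Vesentini's theorem \cite[Sect.\,3.4]{Au}, the function
\[
z\mapsto\log r\big((c+i-K_F(z))^{-1}\big)=-\log{\rm dist}\big(c+i,\spec\,K_F(z)\big)
\]
is subharmonic. It is at most $0$, and it equals $0$ exactly when $c\in\spec\,K_F(z)$. By the maximum principle, $\spec\,K_F(z)$ does not depend on $z$. The operators $K_F(it)$ are self-adjoint, so
\begin{equation}\label{equal}
\norm{\rho_t(pFp)}=\norm{\rho(pFp)}\,,\qquad t\in\R\,.
\end{equation}
By density, \eqref{equal} holds for all self-adjoint $F\in C^*(\G)$.

\smallskip
Each $\rho_t$ is irreducible and $\rho_t(p)=\rho(p)\ne0$. So an element $b\in C^*(\G)$ lies in $\ker\rho_t$ if and only if $\rho_t(p\,v^*b^*bv\,p)=0$ for all $v\in C^*(\G)$. By \eqref{equal}, this condition is independent of $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Keep the notation of Section \ref{decaysec}. The set
\[
\Lambda_\rho:=\big\{\mu\in\Lambda\,\big\vert\,\ker(e^{it\mu}\otimes\rho)=\ker\rho\ \text{for all}\ t\in\R\big\}
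\]
is a linear subspace, because $\widehat\V$ acts on the ideals of $C^*(\G)$. We assume that $\Lambda_\rho\ne\Lambda$ and show that $\rho$ is not generic.

\smallskip
Take a non-zero linear form on $\Lambda$ which vanishes on $\Lambda_\rho$. By Lemmas \ref{decay} and \ref{strip}, $\Lambda_\rho$ contains every $\mu$ with $\mu|_\D=\frac12\log\gamma_j$ for some $j$. The case $j=s$ shows that the form vanishes on $\{\mu\mid\mu|_\D=0\}$. So it can be written as $\mu\mapsto\mu(\exp\Theta)$, with $\Theta\in{\rm Lie}(\D)$.

The derivation $\Theta$ acts on the $i$-th composition factor of $\n$ by the scalar $\lambda_i(\exp\Theta)$. These scalars are not all zero, so $\Theta$ is not nilpotent. On the other hand, ${\rm tr}\big(\Theta|_{\n/\p_j}\big)=\log\gamma_j(\exp\Theta)=0$ for every $j$. Therefore $\Theta$ is nilpotent on $\n/\p_0$.

\smallskip
Let $\mathfrak w$ be the sum of the generalized eigenspaces of $\Theta$ for its non-zero eigenvalues. The generalized eigenspaces grade $\n$, so
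\[
\mathfrak i:=\mathfrak w+[\mathfrak w,\mathfrak w]
\]
is a $\Theta$-invariant ideal of $\n$, and $\Theta$ is nilpotent on $\n/\mathfrak i$. From $\nu\circ\Theta=0$ we get $\nu(\mathfrak w)=0$. From $\mathfrak w\subset\p_0$ we get $\nu([\mathfrak w,\mathfrak w])=0$. Hence $\nu(\mathfrak i)=0$.

\smallskip
We claim that $\mathfrak i$ is $\A$-invariant. Let $h\in\A$. Since $\A$ is connected, (A1) gives
\[
h\Theta h^{-1}-\Theta=\ad(Y'+Y)|_\n\,,\qquad Y'\in\mathfrak k,\ Y\in\n\,.
\]
The left side and $\ad\,Y$ act as zero on all composition factors. So the semisimple operator $\ad\,Y'|_\n$ is nilpotent, and therefore zero. The derivation $h\Theta h^{-1}=\Theta+\ad\,Y$ preserves $\mathfrak i$. It acts as $\Theta$ on the quotients of the lower central series of $\n/\mathfrak i$, so it is nilpotent on $\n/\mathfrak i$. This means that $h\mathfrak w\subset\mathfrak i$, which proves the claim.

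\smallskip
Put $J:=\{i\mid\lambda_i(\exp\Theta)=0\}$. By minimality, $\n_J\subset\mathfrak i$. Also $\n_J\ne0$, since $\Theta$ is nilpotent on $\n/\n_J$ but not on $\n$. The $\A$-invariant ideal $\n_J$ is annihilated by $\nu$, so all the representations in $\overline\Omega$ are trivial on $\exp\n_J$. By \eqref{support}, $\rho$ is trivial on $\N_J$.
\end{proof}

%---------------------------------------------------------------
\subsection{The spectrum of a module in the unit fibre}
%---------------------------------------------------------------

From now on, the notation $\Sc_X$ refers to ${\sf H}=\M$. For a closed $\G$-invariant set $X\subset\widehat\M$ and for any $Z\subset\widehat\G$, put
\[
X^\sharp:=\big\{\rho\in\widehat\G\,\big\vert\,\supp(\rho|_\M)\subset X\big\}\,,\qquad Z^\flat:=\overline{\bigcup_{\rho\in Z}\supp(\rho|_\M)}\,.
\]
By Lemma \ref{calculus}(ii), $\rho\in X^\sharp$ if and only if $\rho(\Sc_X)=0$. So $X^\sharp$ is closed and $\widehat\V$-invariant. The set $Z^\flat$ is closed and $\G$-invariant.

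\begin{lem}\label{sharp}
One has $(X^\sharp)^\flat=X$. If $Z$ is closed and $\widehat\V$-invariant, then $(Z^\flat)^\sharp=Z$.
\end{lem}

\begin{proof}
We use Fell's results on weak containment \cite{Fe}. If $\sigma\in X$, the restriction of ${\rm Ind}_\M^\G\sigma$ to $\M$ is weakly equivalent to the orbit $\G\sigma$. So the support of ${\rm Ind}_\M^\G\sigma$ lies in $X^\sharp$, and $\sigma\in(X^\sharp)^\flat$.

For any $\rho$, the representation ${\rm Ind}_\M^\G(\rho|_\M)$ is the tensor product of $\rho$ with the regular representation of $\V$. It is thus weakly equivalent to $\widehat\V\otimes\rho$. If $\rho\in(Z^\flat)^\sharp$, the continuity of induction shows that $\rho$ is weakly contained in $\widehat\V\otimes Z=Z$. The two opposite inclusions are clear.
\end{proof}

\begin{defn}\label{spectrum}
The {\it spectrum} of a $\G$-module $(T,\E)$ is the closed $\G$-invariant set
\[
\Sigma(\E):=\big\{\sigma\in\widehat\M\,\big\vert\,\sigma(\mathfrak I_\E)=0\big\}\,,\quad\text{where}\quad\mathfrak I_\E:=\{b\in L^1(\M)\mid T(b)=0\}\,.
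\]
\end{defn}

The following lemma lets us localize modules without any use of spectral synthesis.

\begin{lem}\label{filtration}
Let $(T,\E)$ be a non-zero $\G$-module. Then $\Sigma(\E)\ne\emptyset$. Suppose that $\Sigma(\E)\subset X_1\cup\dots\cup X_k$, where the $X_j$ are closed and $\G$-invariant. Then there is a finite chain of closed submodules
\[
\E=\E_0\supset\E_1\supset\dots\supset\E_l=0
\]
such that each $\E_i/\E_{i+1}$ is annihilated by one of the $\Sc_{X_j}$. Moreover, $\Sigma(\E)=\bigcup_i\Sigma(\E_i/\E_{i+1})$.
\end{lem}

\begin{proof}
Put $X:=\Sigma(\E)$. By (S2) for $L^1(\M)$, the set $\Sc_X$ lies in every primitive ideal containing $\mathfrak I_\E$. So $T(w)$ is quasinilpotent for all $w\in\Sc_X$. If $w=w^*$, the entire function $z\mapsto e^{izT(w)}$ has exponential type zero, and by Lemma \ref{calculus}(i) it is $O(|z|^{k_0})$ at infinity on the real axis. By the Phragm\'en--Lindel\"of principle it is a polynomial of degree at most $k_0$. Thus $T(w)^{k_0+1}=0$.

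For self-adjoint $w_1,w_2\in\Sc_X$, the polynomial $z\mapsto T(w_1+zw_2)^{k_0+1}$ vanishes on $\R$, hence also at $z=i$. So the algebra $T(\Sc_X)$ is nil of bounded index. By the Nagata--Higman theorem \cite{Hi}, it is nilpotent. Since $\Sc_\emptyset$ contains a bounded approximate unit of $L^1(\M)$, this excludes $X=\emptyset$.

\smallskip
Define $\E_{i+1}$ as the closed span of $T(\Sc_{X_j})\E_i$, letting $j$ run cyclically through $1,\dots,k$. These spaces are $\G$-invariant, because each $\Sc_{X_j}$ is stable under conjugation by $\G$. As $\Sc_{X_k}\cdots\Sc_{X_1}\subset\Sc_X$, the chain reaches $0$.

Finally, $\mathfrak I_\E$ is contained in each of the ideals $\mathfrak I_{\E_i/\E_{i+1}}$, and it contains their product, taken in order of decreasing $i$. Kernels of irreducible unitary representations are prime, and the last assertion follows.
\end{proof}

The next lemma is the second use of $\Upsilon$. It carries a relation from a Banach space to unitary representations.

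\begin{lem}\label{transfer}
Let $(T,\E)$ be a separable $\G$-module and let $F\in L^1(\G)$. If $T(\chi F)=0$ for all $\chi\in\widehat\V$, then $\rho(F)=0$ for all $\rho\in\Sigma(\E)^\sharp$.
\end{lem}

\begin{proof}
By \eqref{fourier} and the injectivity of the Fourier transform on $L^1(\V,\E)$, the function $\Upsilon_T(F)\xi$ vanishes almost everywhere for each $\xi\in\E$. Since $\E$ is separable, $F_x\in\mathfrak I_\E$ for almost all $x$. For such $x$ the element $F_x$ vanishes on $\Sigma(\E)\supset\supp(\rho|_\M)$, so $\rho(F_x)=0$. Hence $\Upsilon_\rho(F)=0$ almost everywhere, and \eqref{fourier} gives $\rho(F)=0$.
\end{proof}

%---------------------------------------------------------------
\subsection{Proof of Theorem \ref{crucial}}\label{proofcrucial}
%---------------------------------------------------------------

We need the following theorem of Poguntke \cite{Po2}, which builds on the work of Green \cite{Gr}. Only its last sentence will be used.

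\begin{thm}\label{projection}
Let $\rho$ be an irreducible unitary representation of a connected Lie group ${\sf H}$. Then $\rho\big(C^*({\sf H})\big)$ has a non-zero closed ideal isomorphic to $\mathbb K(\mathcal H)\otimes\mathcal T$, where $\mathcal H$ is a Hilbert space, possibly finite-dimensional, and $\mathcal T$ is $\mathbb C$ or a simple non-commutative torus. In particular, $\rho\big(C^*({\sf H})\big)$ contains a non-zero projection.
\end{thm}

\begin{proof}[Proof of Theorem \ref{crucial}]
We argue by induction on $\dim\G$, the case of dimension $0$ being trivial. Spectral radii do not increase when one passes to a closed submodule or to a quotient. So it is enough to find $a$ for some subquotient of $\E$, and we may assume that $\E$ is separable. Put $X:=\Sigma(\E)$. For $J\in\mathcal J$, let $X_J\subset\widehat\M$ be the closed $\G$-invariant set of the representations which are trivial on $\N_J$.

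\smallskip
{\it Step 1: the non-generic case.} Suppose that $X\subset\bigcup_JX_J$. By Lemma \ref{filtration}, some non-zero subquotient of $\E$ is annihilated by some $\Sc_{X_J}$. The latter contains $\delta_n*f-f$ for all $n\in\N_J$ and $f\in C_{\rm c}(\M)$. So the subquotient is a module over $\G/\N_J$. This group is symmetric by (S1) and has smaller dimension. We apply the induction hypothesis and lift the resulting function to a self-adjoint element of $C_{\rm c}(\G)$.

\smallskip
{\it Step 2: the choice of $a$.} Assume now that $X\not\subset\bigcup_JX_J$, and put $Z:=X^\sharp$. Since $Z^\flat=X$, the relatively open set $Z^\circ:=Z\setminus\bigcup_JX_J^\sharp$ of the generic points of $Z$ is not empty.

The set $Z$ is the spectrum of a separable $C^*$-algebra. So it is a Baire space, and the functions $\rho\mapsto\norm{\rho(b)}$, $b\in C^*(\G)$, are lower semicontinuous on it \cite[Ch.\,3]{Di2}. Each of them has a residual set of continuity points. By separability, there is a point $\rho_0\in Z^\circ$ at which all of them are continuous.

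Approximating the projection of Theorem \ref{projection}, we find $a=a^*\in C_{\rm c}(\G)$ such that
\begin{equation}\label{gap}
\norm{\rho(a^2-a)}<\tfrac18\qquad\text{and}\qquad\norm{\rho(a)}>\tfrac12
\end{equation}
for $\rho=\rho_0$. Then \eqref{gap} holds on a relatively open neighborhood $O\subset Z^\circ$ of $\rho_0$. By lower semicontinuity,
\begin{equation}\label{closedgap}
\norm{\rho(a^2-a)}\le\tfrac18\qquad\text{for all}\ \rho\in\overline O\,.
\end{equation}

{\it Step 3: localization of the module.} By Theorem \ref{rigid}, $O$ is $\widehat\V$-invariant. Hence so are the closed sets $\overline O$ and $Z\setminus O$. Put $Y:=(\overline O)^\flat$ and $Y_1:=(Z\setminus O)^\flat$. Lemma \ref{sharp} gives
\[
X=Y\cup Y_1\,,\qquad Y^\sharp=\overline O\,,\qquad Y_1^\sharp=Z\setminus O\,.
\]
In particular $X\not\subset Y_1$. Apply Lemma \ref{filtration} to the cover $\{Y,Y_1\}$. One of the resulting subquotients $(T',\E')$ satisfies $\Sigma(\E')\subset X$ and $\Sigma(\E')\not\subset Y_1$. By Lemma \ref{calculus}(ii) it is not annihilated by $\Sc_{Y_1}$, so $T'(\Sc_Y)=0$.

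The subset $\Sigma(\E')^\sharp$ of $Z$ is not contained in $Z\setminus O$, since otherwise Lemma \ref{sharp} would give $\Sigma(\E')\subset Y_1$. We fix
\[
\rho_1\in O\cap\Sigma(\E')^\sharp.
\]

{\it Step 4: an idempotent.} Let $\mathfrak K$ be the closed span of $L^1(\G)*\Sc_Y*L^1(\G)$. It is a $^*$-ideal, stable under multiplication by $\widehat\V$ and annihilated by $T'$. The quotient $\mathfrak B:=L^1(\G)/\mathfrak K$ is symmetric, and its irreducible $^*$-representations are the elements of $Y^\sharp=\overline O$.

By (S3) and \eqref{closedgap}, the image $\dot a$ of $a$ in $\mathfrak B$ satisfies $r(\dot a^2-\dot a)\le1/8$. On the circle $|\zeta-1|=1/2$ one has $|\zeta^2-\zeta|\ge1/4$, so this circle misses the spectrum of $\dot a$. As it does not surround $0$, the Riesz idempotent
\[
P:=\frac1{2\pi i}\oint_{|\zeta-1|=1/2}(\zeta-\dot a)^{-1}d\zeta
\]
belongs to $\mathfrak B$. By \eqref{gap}, the self-adjoint operator $\rho_1(a)$ has a spectral value inside the circle. Therefore $\rho_1(P)\ne0$.

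\smallskip
{\it Step 5: the idempotent acts non-trivially.} The connected group $\widehat\V$ acts on $\mathfrak B$ by automorphisms, with norm continuous orbit maps. So $\chi\mapsto T'(\chi P)$ is a norm continuous family of idempotents in $\mathbb B(\E')$. Suppose that $T'(P)=0$. A non-zero idempotent has norm at least $1$, so $T'(\chi P)=0$ for all $\chi$. Lemma \ref{transfer}, applied to a preimage of $P$ in $L^1(\G)$, gives $\rho_1(P)=0$. This contradicts Step 4.

Thus $T'(P)\ne0$, which means that $T'(a)$ has a spectral value inside the circle. We conclude that $r\big(T(a)\big)\ge r\big(T'(a)\big)>1/2$.
\end{proof}

%---------------------------------------------------------------
\section{The case of arbitrary groups}\label{general}
%---------------------------------------------------------------

%---------------------------------------------------------------
\subsection{The main results}
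%---------------------------------------------------------------

In this section $\G$ is any locally compact group.

\begin{thm}\label{modules}
Assume that $\G$ or $\G_0$ is symmetric. For every non-zero $\G$-module $(T,\E)$ there is a self-adjoint $a\in C_{\rm c}(\G)$ with $r\big(T(a)\big)>0$.
\end{thm}

\begin{proof}
By van Dantzig's theorem, $\G$ has an open subgroup $\G_1$ with $\G_1/\G_0$ compact. By the Gleason--Yamabe theorem, $\G_1$ has arbitrarily small compact normal subgroups ${\sf C}$ such that $\G_1/{\sf C}$ is a Lie group. Fix $\xi\in\E\setminus\{0\}$. If ${\sf C}$ is small enough, the average $\int_{\sf C}T(c)\xi\,dc$ is not zero. So the space $\E^{\sf C}$ of ${\sf C}$-fixed vectors is a non-zero module over $\G_1/{\sf C}$.

Let ${\sf L}$ be the identity component of $\G_1/{\sf C}$. Its preimage in $\G$ is the open subgroup $\G_0{\sf C}$, and ${\sf L}\cong\G_0/(\G_0\cap{\sf C})$. Under either hypothesis, ${\sf L}$ is symmetric by (S1). Theorem \ref{crucial} gives a self-adjoint element of $C_{\rm c}({\sf L})$ which is not quasinilpotent on $\E^{\sf C}$. Pull it back to $\G_0{\sf C}$ and extend it by zero. With suitably normalized Haar measures, the resulting $a\in C_{\rm c}(\G)$ induces the same operator on $\E^{\sf C}$.
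\end{proof}

\begin{thm}\label{main}
\begin{enumerate}
\item[(i)] Every symmetric locally compact group is Wiener.
\item[(ii)] Every locally compact group with symmetric identity component is weakly Wiener.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\mathfrak I$ be a proper closed two-sided ideal of $L^1(\G)$. Left translations make $L^1(\G)/\mathfrak I$ a non-zero $\G$-module, on which $T(a)$ is left multiplication by $a+\mathfrak I$. Under either hypothesis, Theorem \ref{modules} shows that $L^1(\G)/\mathfrak I$ has an element of positive spectral radius. So this quotient is not a radical algebra, and $\mathfrak I$ lies in a primitive ideal. If $\G$ is symmetric, (S2) says that this ideal is the kernel of an irreducible unitary representation.
\end{proof}

The two classical forms of Wiener's theorem follow.

\begin{cor}\label{tauber}
Let $\G$ be a symmetric locally compact group.
\begin{enumerate}
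\item[(i)] The two-sided translates of a set $\mathcal F\subset L^1(\G)$ span a dense subspace if and only if no $\rho\in\widehat\G$ annihilates $\mathcal F$.
\item[(ii)] Every non-zero weak$^*$-closed subspace of $L^\infty(\G)$ which is invariant under left and right translations contains all the coefficients of some $\rho\in\widehat\G$.
\end{enumerate}
\end{cor}

\begin{proof}
The closed two-sided ideals of $L^1(\G)$ are its closed subspaces invariant under two-sided translations. Apply Theorem \ref{main} to the closed span in (i), and to the pre-annihilator of the subspace in (ii).
\end{proof}

%---------------------------------------------------------------
\subsection{Crossed products with unital coefficients}\label{crossed}
%---------------------------------------------------------------

Let $\alpha$ be a strongly continuous action of $\G$ by isometric $^*$-automorphisms of a non-zero unital Banach $^*$-algebra $\mathcal A$. The space $L^1(\G,\mathcal A)$ becomes a Banach $^*$-algebra $L^1_\alpha(\G,\mathcal A)$ under
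\[
(\Phi*\Psi)(x):=\int_\G\Phi(y)\,\alpha_y\big[\Psi(y^{-1}x)\big]\,dy\,,\qquad\Phi^*(x):=\Delta(x)^{-1}\alpha_x\big[\Phi(x^{-1})\big]^*.
\]

\begin{cor}\label{crossedcor}
If $\G$ or $\G_0$ is symmetric, then $L^1_\alpha(\G,\mathcal A)$ is weakly Wiener. If $L^1_\alpha(\G,\mathcal A)$ is symmetric, then it is Wiener.
\end{cor}

\begin{proof}
The map $F\mapsto F1_{\mathcal A}$ identifies $L^1(\G)$ with a closed $^*$-subalgebra which contains an approximate unit of $L^1_\alpha(\G,\mathcal A)$. The isometric representation $[T(g)\Phi](x):=\alpha_g[\Phi(g^{-1}x)]$ integrates to left multiplication by this subalgebra, so it preserves every closed ideal. Theorem \ref{modules} then shows that no non-zero quotient is radical.

If $L^1_\alpha(\G,\mathcal A)$ is symmetric, then so is $\G$, by (S1). The second assertion now follows from the first one and (S2).
\end{proof}

%---------------------------------------------------------------
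\subsection{A regularity result}\label{regular}
%---------------------------------------------------------------

The group $\G$ is called {\it $^*$-regular} \cite{BLSV} if every closed subset of $\widehat\G$ is the set of common zeros of an ideal of $L^1(\G)$. For exponential groups this is equivalent to symmetry \cite{Bo1,Po1}. The link with polynomially induced duals is due to Boidol \cite{Bo2}. In our setting, the passage from Theorem \ref{rigid} to $^*$-regularity is short.

\begin{cor}\label{starregular}
Every connected symmetric locally compact group is $^*$-regular.
\end{cor}

\begin{proof}
Call a subset of $\widehat\G$ a hull if it is the set of common zeros of an ideal of $L^1(\G)$. A finite union of hulls is a hull, because kernels of irreducible representations are prime.

\smallskip
Suppose first that $\G$ is a Lie group, and argue by induction on the dimension. Let $Z\subset\widehat\G$ be closed and let $Z^\circ$ be the set of its generic points. Then
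\[
Z=\overline{Z^\circ}\cup\bigcup_{J\in\mathcal J}\big(Z\cap\widehat{\G/\N_J}\big)\,.
\]
By Theorem \ref{rigid} and Lemma \ref{sharp}, $\overline{Z^\circ}=Y^\sharp$ for some closed invariant $Y\subset\widehat\M$. This is the hull of the ideal spanned by $L^1(\G)*\Sc_Y*L^1(\G)$. By induction, each remaining set is the hull of an ideal of $L^1(\G/\N_J)$, hence of its preimage in $L^1(\G)$. So $Z$ is a hull.

\smallskip
In general, let $Z$ be closed and $\rho\notin Z$. As in the proof of Theorem \ref{modules}, there is a compact normal subgroup ${\sf C}$ such that $\G/{\sf C}$ is a Lie group and $\rho$ has non-zero ${\sf C}$-fixed vectors. By irreducibility, $\rho$ is trivial on ${\sf C}$. The first part gives $F\in L^1(\G/{\sf C})\subset L^1(\G)$ which vanishes on $Z\cap\widehat{\G/{\sf C}}$ but not at $\rho$. The other elements of $Z$ have no non-zero ${\sf C}$-fixed vectors, so they annihilate $F$ as well.
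\end{proof}

\end{document}
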